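\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand\highlight[1]{\par\medskip\noindent\textbf{\sffamily #1.}}
\newcommand\nat{\mathbb N}
\newcommand\dn[1]{{\downarrow_{#1}}}
\newcommand\up[1]{{\uparrow_{#1}}}
\newcommand\lab[1]{\langle #1\rangle}
\newcommand\Ss{\mathcal S}
\newcommand\Js{\mathcal J}
\newcommand\rs{\mathsf r}

\title{Separating Regular Cost Functions at Every Level $\Sigma_n$\\ of the Quantifier Alternation Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Regular cost functions are a quantitative extension of regular languages. They assign a number or $\infty$ to each word, and they are compared through the sets on which they are bounded. Such a function belongs to the level $\Sigma_n$ of the quantifier alternation hierarchy when it is equivalent to a function whose sublevel sets are $\Sigma_n$ languages.

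  We prove that membership and separation for regular cost functions are decidable at the levels $\Sigma_n$ and $\Pi_n$, for every $n$, with or without the successor relation. The proof rests on a transfer theorem that removes one quantifier block at a time. It applies to counter automata that may ask an oracle whether a factor of their input resembles a word accepted by another automaton. As an application to ordinary languages, one can decide whether a regular language lies within bounded edit distance of a $\Sigma_n$ language.
\end{abstract}

\section{Introduction}

How many quantifier alternations does a given property of words require? This question has guided much of the work on logic and finite automata. It is usually approached through two decision problems. For a logical fragment, the \emph{membership problem} asks whether an input property can be expressed in the fragment. The \emph{separation problem} takes two properties, and asks for a sentence that follows from the first and excludes the second. The fragments we consider are the levels $\Sigma_n$ of first-order logic, made of the sentences with $n$ blocks of quantifiers, the outermost being existential.

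\highlight{Motivation} Many properties involve a bound whose value is left open: every request is answered within bounded time, a word is a product of boundedly many factors of some kind, a document can be repaired with boundedly many edits. Questions about such bounds underlie Hashiguchi's limitedness theorem~\cite{Has} and Kirsten's solution of the star height problem~\cite{Kir}. Colcombet's \emph{regular cost functions}~\cite{Col09,Col13} provide their general setting, and contain the regular languages as a special case. Our goal is to solve membership and separation for $\Sigma_n$ in this setting.

An algorithm for languages does not suffice. Given cost functions $f$ and $g$, one has to decide whether \emph{for every} $b$ \emph{there exists} $N$ such that the languages $\{f\leqslant b\}$ and $\{g\geqslant N\}$ are separable. An algorithm for languages answers this for one pair $(b,N)$ at a time, which yields no semi-decision procedure in either direction.

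\highlight{State of the Art} For languages, Place and Zeitoun solved separation for $\Sigma_2$ and membership for $\Sigma_3$~\cite{PZhigher}, and Place went one level further~\cite{Pla}. Their transfer theorem~\cite{PZsucc}, which follows work of Straubing~\cite{Str}, lifts such results to the signature with successor, that is, to the dot-depth hierarchy. A recent preprint~\cite{DD} obtains decidability at every level of the dot-depth hierarchy. We therefore claim no novelty for the case of our theorem in which both inputs are languages. Our proof does not use any of these algorithms.

For cost functions, Kuperberg characterized the quantitative version of first-order logic by aperiodicity~\cite{Kup}, which makes its membership problem decidable. We are not aware of earlier results on the alternation hierarchy in this setting.

\highlight{Contributions} We prove that $\Sigma_n$-separation is decidable for regular cost functions, for all $n\geqslant1$. We work with \emph{oracle automata}, whose counters have levels. A counter of level $m$ counts the factors that satisfy the small $\Sigma_m$ sentences true in some word of an auxiliary automaton. We show two results.
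\begin{enumerate}
\item Oracle automata can express that the input cannot be separated by $\Sigma_n$ from the words of a given oracle automaton.
\item Satisfiability for automata of level $m$ reduces to satisfiability for automata of level $m-1$. This is our transfer theorem.
\end{enumerate}
At level $0$, we reach the emptiness problem for the $\omega BS$-automata of Boja\'nczyk and Colcombet~\cite{BC}.

Several ingredients are borrowed. Lemma~\ref{lem:insert} is the classical inequality for polynomial closure~\cite{PW,PZgeneric}. Generating inseparable pairs by insertions between idempotents is the idea behind the $\Sigma_2$ algorithm of~\cite{PZhigher}. Our bound on the nesting of insertions combines Simon's factorization forests~\cite{Sim} with the stabilization argument of Leung~\cite{Leu}, in the manner of~\cite{Col13}.

\highlight{Organization of the Paper} Section~\ref{sec:prelim} defines the problems and Section~\ref{sec:overview} states the results. Oracle automata are introduced in Section~\ref{sec:tools}. Section~\ref{sec:transfer} contains the transfer theorem and the proof of the main result.

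\section{Preliminaries}\label{sec:prelim}

\highlight{Cost Functions} Fix a finite alphabet $A$. For $f,g:A^*\to\nat\cup\{\infty\}$, we write $g\preccurlyeq f$ when $g$ is bounded on every set on which $f$ is bounded. The functions are \emph{equivalent} when $g\preccurlyeq f\preccurlyeq g$.

A \emph{$B$-automaton} is a nondeterministic automaton with counters that can be incremented and reset. It maps a word to the least $b$ such that, in some accepting run, no counter exceeds $b$. An \emph{$S$-automaton} can also \emph{check} a counter, which resets it. It maps a word to the supremum of the $N$ such that, in some accepting run, all checked values are at least $N$. Here $\inf\emptyset=\infty$ and $\sup\emptyset=0$. By Colcombet's duality theorem~\cite{Col09}, an automaton of either kind can be effectively converted into one of the other kind that computes an equivalent function. The functions obtained in this way, up to equivalence, are the \emph{regular cost functions}. A language $L$ is identified with the function $\chi_L$ that is $0$ on $L$ and $\infty$ elsewhere.

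\highlight{Logics} To treat several signatures at once, fix a morphism $\eta$ from $A^*$ to a finite monoid. Let $\Sigma_0$ be the class of languages recognized by $\eta$. Let $\Pi_n$ consist of the complements of $\Sigma_n$ languages, and let $\Sigma_{n+1}$ consist of the finite unions of products $K_0a_1K_1\cdots a_rK_r$ with $a_i\in A$ and $K_i\in\Pi_n$.

When $\eta$ is trivial, this gives the logic $\Sigma_n(<)$. When $\eta$ tells the empty word from the others, it gives $\Sigma_n(<,+1,\mathit{min},\mathit{max})$, up to the treatment of the empty word. For every $\eta$ and $n\geqslant1$, the class $\Sigma_n$ is closed under union, intersection and concatenation, with or without a letter in between. See~\cite{PZgeneric} for these facts.

\highlight{Separation} A function $h$ is a \emph{$\Sigma_n$ function} when all its sublevel sets $\{h\leqslant b\}$, $b\in\nat$, belong to $\Sigma_n$. The \emph{separation problem} asks, given regular cost functions $f$ and $g$, whether there is a $\Sigma_n$ function $h$ with
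\[ g\preccurlyeq h\preccurlyeq f. \]
The \emph{membership problem} is the case $f=g$. Both problems are defined likewise for $\Pi_n$. Taking $f=\chi_L$ and $g=\chi_{A^*\setminus L'}$ gives the usual separation of $L$ from $L'$.

Membership cannot be read off the sublevel sets of the input. Over two letters, let $f(u)$ be the length of the longest block of $a$'s in $u$. This is a $\Pi_2(<)$ function. It is equivalent to $u\mapsto f(u)+(|u|\bmod2)$, which has no first-order definable sublevel set.

\highlight{Preorders} We let $u\leqslant_{0,k}v$ when $\eta(u)=\eta(v)$. We let $u\leqslant_{n+1,k}v$ when for every factorization $u=u_0a_1u_1\cdots a_ru_r$ with $a_i\in A$ and $0\leqslant r\leqslant k$, there is a factorization $v=v_0a_1v_1\cdots a_rv_r$ with $v_i\leqslant_{n,k}u_i$ for all $i$. The associated equivalence is written $\equiv_{n,k}$.

\begin{fact}\label{fct:pre}\leavevmode
\begin{enumerate}[label=(\alph*)]
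\item Each $\leqslant_{n,k}$ is a preorder of finite index, compatible with concatenation. It gets finer when $n$ or $k$ grows. Moreover, $u\leqslant_{n+1,k}v$ implies $v\leqslant_{n,k}u$.
\item A language is in $\Sigma_n$ iff it is upward closed for $\leqslant_{n,k}$ for some $k$.
\item Let $n\geqslant1$. For all $k,r$, there is $k'$ such that $u_1\cdots u_r\leqslant_{n,k'}v$ implies $v=v_1\cdots v_r$ with $u_i\leqslant_{n,k}v_i$ for all $i$.
\end{enumerate}
\end{fact}

Items (a) and (b) are standard inductions on $n$. For (c), the product of the upward closures of the $u_i$ is in $\Sigma_n$, and there are finitely many such products, so (b) applies.

\begin{lemma}\label{lem:insert}
Let $n\geqslant1$. If $w\equiv_{n,k}ww$ and $y\leqslant_{n-1,k}w$, then $w\leqslant_{n,k}wyw$.
\end{lemma}

\begin{proof}
We may replace the left-hand side by $w^{k+3}$. A factorization of this word that singles out at most $k$ letters misses one of the $k+1$ inner copies of $w$. Replacing that copy by $y$ gives a matching factorization of a word $w^iyw^j$ with $i,j\geqslant1$. This one is in turn matched in the equivalent word $wyw$.
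\end{proof}

We use Ramsey's theorem in the following form: given a finite semigroup and a number $r$, every long enough sequence of elements contains $r$ consecutive nonempty blocks whose products are one and the same idempotent.

\section{Overview of the Main Result}\label{sec:overview}

\begin{theorem}\label{thm:main}
Given $\eta$, $n\geqslant1$ and regular cost functions $f$ and $g$, one can decide whether there is a $\Sigma_n$ function $h$ such that $g\preccurlyeq h\preccurlyeq f$. The same holds for $\Pi_n$.
\end{theorem}

\begin{corollary}
For every $n\geqslant1$, membership of a regular cost function is decidable for $\Sigma_n(<)$, for $\Sigma_n(<,+1,\mathit{min},\mathit{max})$, and for the corresponding levels $\Pi_n$.
\end{corollary}

In particular, one can compute the least level of any function definable in the quantitative first-order logic of~\cite{Kup}. Such a function lies in some level, because the quantifier ``for all but at most $b$ positions'' unfolds into two blocks whatever $b$ is. It then suffices to try the levels in turn.

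The theorem also answers a question on ordinary languages. Two languages are \emph{close} when there is $d$ such that every word of either one is within edit distance $d$ of the other.

\begin{corollary}
Given a regular language $L$ and $n\geqslant1$, one can decide whether $L$ is close to a $\Sigma_n$ language.
\end{corollary}

\begin{proof}
Let $K$ be upward closed for $\leqslant_{n,k}$, and write $[u]$ for the upward closure of $u$. The set of words within distance $1$ of $K$ is the union of the finitely many languages $[u]x[v]$ such that $uyv\in K$ and $|x|,|y|\leqslant1$. So it belongs to $\Sigma_n$. It follows that $L$ is close to a $\Sigma_n$ language iff it is contained in a $\Sigma_n$ language on which the distance to $L$ is bounded. This distance is computed by a $B$-automaton that guesses and counts the edits. Apply Theorem~\ref{thm:main} with this function as $g$, and with $f=\chi_L$.
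\end{proof}

\section{Tools: Families, Oracle Automata, Profiles}\label{sec:tools}

\subsection{Families}

A \emph{family} $X$ gives a language $X(b,N)$ for all integers $b\geqslant1$ and $N\geqslant2$, which grows with $b$ and shrinks with $N$. It is \emph{satisfiable} when there is $b$ such that $X(b,N)\neq\emptyset$ for all $N$. We write $X\sqsubseteq Y$ when
\[ \forall b\ \exists b'\ \forall N\ \exists N'\qquad X(b,N')\subseteq Y(b',N), \]
and $X\approx Y$ when $X\sqsubseteq Y\sqsubseteq X$. The relation $\sqsubseteq$ is transitive, and $\approx$ preserves satisfiability. Union, intersection and concatenation are defined pointwise. We also set
\begin{align*}
\dn nX(b,N)&=\{u\mid u\leqslant_{n,N}v\text{ for some }v\in X(b,N)\},\\
\up nX(b,N)&=\{u\mid v\leqslant_{n,N}u\text{ for some }v\in X(b,N)\}.
\end{align*}
All these operations are monotone for $\sqsubseteq$.

\subsection{Oracle Automata}

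An \emph{oracle automaton}, or simply an automaton, is a nondeterministic finite automaton with $\varepsilon$-transitions, equipped with finitely many $B$-counters and $S$-counters. On each counter, a transition either does nothing, increments, resets or, for an $S$-counter, checks. Each $S$-counter comes with a \emph{level} in $\nat$, a set of \emph{marked} states, and an \emph{oracle}, which is itself an automaton. The nesting of oracles is finite. An automaton has \emph{level at most $m$} when no level above $m$ occurs anywhere in this nesting.

Fix $(b,N)$. A path is \emph{$b$-bounded} when no $B$-counter is incremented more than $b$ times without being reset in between. Consider an $S$-counter of level $m$ with oracle $Q$. Its resets and checks cut a path into possibly empty subpaths, called \emph{zones}.
\begin{itemize}
\item A \emph{piece} is a subpath of a zone that starts and ends in marked states and contains an increment of the counter.
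\item A piece is \emph{valid} when its label belongs to $\up mQ(b,N)$.
\item A zone is \emph{large} when it contains $N$ valid pieces that do not overlap.
\end{itemize}
A \emph{$(b,N)$-run} is a $b$-bounded path from an initial state to a final state in which, for each $S$-counter, every zone followed by a check is large. An automaton $P$ defines a family, also written $P$: the language $P(b,N)$ is the set of labels of its $(b,N)$-runs.

An ordinary $S$-counter is obtained by choosing level $0$, marking all states, and taking an oracle that accepts $A^*$. Automata are closed under intersection, by the product construction. They are also closed under union and concatenation. For these last two operations, a counter common to several operands need not be duplicated: it is reset between them.

\begin{fact}\label{fct:oracle}
Assume that $\up mQ\approx\up mQ'$. If $P'$ is obtained from $P$ by replacing the oracle $Q$ of a counter of level at most $m$ with $Q'$, then $P\approx P'$.
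\end{fact}

Indeed, a counter of level $m'\leqslant m$ uses $Q$ only through $\up{m'}Q$, which equals $\up{m'}\up mQ$.

\subsection{Profiles}

A \emph{profile} of $P$ consists of a source state, a target state, and a tag for each counter. A path \emph{has} this profile at $(b,N)$ when it is $b$-bounded, goes from the source to the target, and satisfies all the tags, which are as follows.
\begin{itemize}
\item The tag of a $B$-counter is $\rs$ (there is a reset), $1$ (there is an increment but no reset), or $0$ (there is neither).
\item The tag of an $S$-counter may be $\lab x$, with $x\in\{0,1\}$. There must then be a single zone, which must be large if $x=1$.
\item It may also be $\lab{d,x}$, with $d,x\in\{0,1\}$. There must then be at least two zones. Every zone followed by a check must be large, except that the first zone is exempt if $d=1$. If $x=1$, the last zone must be large.
\end{itemize}
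Thus $x=1$ is a credit offered to what follows, and $d=1$ is a debt left to what precedes. A path may have several profiles. A profile is \emph{accepting} when its source is initial, its target is final and it has no debt. The $(b,N)$-runs are exactly the paths with an accepting profile at $(b,N)$.

With a zero added, profiles form a finite semigroup. A product is zero if the states do not match. Tags of $B$-counters multiply by taking the maximum for $0<1<\rs$. For $S$-counters,
\begin{gather*}
\lab x\lab{x'}=\lab{x\vee x'},\qquad \lab x\lab{d,x'}=\lab{d\wedge\neg x,x'},\qquad \lab{d,x}\lab{x'}=\lab{d,x\vee x'},\\
\lab{d,x}\lab{d',x'}=\lab{d,x'}\quad\text{if }d'\leqslant x,
\end{gather*}
and the whole product is zero in the remaining case. The word ``profile'' never refers to zero.

A sequence of profiles is \emph{$b$-bounded} when, for each $B$-counter, every block without the tag $\rs$ contains the tag $1$ at most $b$ times. This holds for the profiles of consecutive subpaths of a $b$-bounded path. A profile is \emph{stable} when it is idempotent and no $B$-counter has the tag $1$. Observe that if $b+1$ consecutive blocks of a $b$-bounded sequence have the same nonzero idempotent product, then this product is stable.

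\begin{lemma}\label{lem:prof}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $\pi_1,\dots,\pi_r$ have profiles $s_1,\dots,s_r$ at $(b,N)$, with nonzero product $s$. If $\pi_1\cdots\pi_r$ is $b'$-bounded and $b'\geqslant b$, then it has profile $s$ at $(b',N)$. If the sequence $s_1,\dots,s_r$ is $b$-bounded, one may take $b'=b(b+2)$.
\item If $\pi_1\cdots\pi_r$ has profile $s$ at $(b,r(N+1))$, then the $\pi_i$ have profiles at $(b,N)$ whose product is $s$.
\item For each profile $s$, one can compute an automaton $P_s$, with the same $S$-counters as $P$, such that $P_s(b,N)$ is the set of labels of the paths with profile $s$ at $(b,N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), a zone that contains a large zone is large, and the product records which debts are paid by credits. If the sequence is $b$-bounded, a subpath without reset of a given $B$-counter contains increments from at most $b+2$ of the $\pi_i$.

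For (b), consider a zone that $s$ requires to be large. At most $r-1$ of its $r(N+1)$ pieces are cut, so some $\pi_i$ contains $N$ of them. If the zone is followed by a check in $\pi_i$, nothing has to be recorded. Otherwise, give a credit to $\pi_i$, and a debt to the subpath containing the check that follows the zone, if there is one. If $s$ has a debt, pass it to the subpath containing the first reset or check. Give no other credits or debts.

For (c), the finite control verifies the endpoints and which actions occur. For a debt, the first reset or check is executed as a reset. For a credit, a final check is added.
\end{proof}

\section{The Transfer Theorem}\label{sec:transfer}

\begin{theorem}\label{thm:transfer}
Let $m\geqslant1$. From an automaton $P$ of level at most $m$, one can compute an automaton $\widetilde P$ of level at most $m-1$ such that $\up{m-1}P\approx\up{m-1}\widetilde P$. In particular, $P$ is satisfiable iff $\widetilde P$ is.
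\end{theorem}

The theorem relies on two propositions. The first one says that automata are closed under $\dn n$.

\begin{proposition}\label{prop:down}
Let $n\geqslant1$. From an automaton $P$, one can compute an automaton $\Diamond_nP\approx\dn nP$. All its $S$-counters have level $n-1$, and their oracles have the same $S$-counters as $P$.
\end{proposition}

The second one trades a counter of level $m$ for counters of level $m-1$.

\begin{proposition}\label{prop:lower}
Let $m\geqslant1$ and let $P$ have level at most $m$. Let $c$ be a counter of $P$ of level $m$, with oracle $Q$, and let $C$ be the set of the other $S$-counters of $P$. One can compute an automaton $P'$ such that $P\sqsubseteq P'\sqsubseteq\dn mP$ and:
\begin{enumerate}[label=(\roman*)]
\item the $S$-counters of $P'$ are those of $C$ and new counters of level $m-1$;
\item in the oracle of a new counter, the $S$-counters are those of $Q$, those of $C$, and counters of level $m-1$ whose own oracles have $C$ as their set of $S$-counters.
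\end{enumerate}
\end{proposition}

They are proved in Sections~\ref{sec:down} and~\ref{sec:lower}. We first derive the two theorems from them.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Call an automaton of level at most $m$ \emph{clean} when its counters of level $m$ have clean oracles, and its other $S$-counters have oracles of level at most $m-1$. Its \emph{weight} is the sum, over its counters of level $m$, of one plus the weight of their oracle.

We first treat a clean automaton $P$, by induction on its weight. If the weight is $0$, take $\widetilde P=P$. Otherwise, apply Proposition~\ref{prop:lower}. Since $\dn mP\sqsubseteq\up{m-1}P$ by Fact~\ref{fct:pre}(a), we have $\up{m-1}P\approx\up{m-1}P'$. We now modify $P'$ in two steps, both of which preserve it up to $\approx$ by Fact~\ref{fct:oracle}.
\begin{itemize}
\item The innermost oracles described in (ii) have $C$ as their set of $S$-counters. So they are clean and lighter than $P$. Replace them using the induction hypothesis.
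\item The oracle of each new counter is now clean. Its counters of level $m$ come from $Q$ and from $C$, so it is lighter than $P$. Replace it using the induction hypothesis.
\end{itemize}
The resulting automaton is clean and no longer has the counter $c$. A last use of the induction hypothesis gives $\widetilde P$.

Finally, any automaton of level at most $m$ can be made clean up to $\approx$, by induction on the nesting. Make its oracles clean, and apply the previous case to the oracles of the counters of level less than $m$.
\end{proof}

\begin{corollary}\label{cor:sat}
Satisfiability of oracle automata is decidable.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:transfer}, we may assume that all levels are $0$. We use induction on the nesting. For an oracle $Q$, we can compute the set $G$ of the elements $g$ such that $Q\cap\eta^{-1}(g)$ is satisfiable. Then $\up0Q\approx\eta^{-1}(G)$, so Fact~\ref{fct:oracle} lets us replace $Q$ by this regular language. The finite control can now guess valid pieces and count them with an ordinary $S$-counter.

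It remains to treat ordinary counters. An $\omega BS$-automaton reads infinite words and must reset each counter infinitely often. The values at the resets must be bounded for $B$-counters, and must tend to infinity for $S$-counters. Its emptiness is decidable~\cite{BC}. We build one that reads an infinite sequence of paths of our automaton, each from an initial to a final state. It guesses which zones will be checked, increments $S$-counters only there, and resets them at the checks. Between two paths, it increments the $S$-counters arbitrarily often and resets all counters. It accepts some word iff our automaton is satisfiable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $f$ is computed by a $B$-automaton $F$ and $g$ by an $S$-automaton $G$. As families, $F(b,N)=\{f\leqslant b\}$ and $G(b,N)=\{g\geqslant N\}$.

A suitable $h$ exists iff each set $\{f\leqslant b\}$ is contained in some $K_b\in\Sigma_n$ on which $g$ is bounded. Indeed, given $h$, take for $K_b$ one of its sublevel sets. Given the $K_b$, take $h(u)=\inf\{b\mid u\in K_b\}$.

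By Fact~\ref{fct:pre}(b), such a $K_b$ exists iff $(F\cap\dn nG)(b,N)$ is empty for some $N$. Hence $h$ exists iff the automaton $F\cap\Diamond_nG$ is not satisfiable, and Corollary~\ref{cor:sat} applies. For $\Pi_n$, use $G\cap\Diamond_nF$ instead.
\end{proof}

\subsection{From $\Sigma_n$ to Oracles}\label{sec:down}

We prove Proposition~\ref{prop:down}. While reading $u$, the automaton $\Diamond_nP$ simulates $P$ on a word obtained from $u$ by inserting factors. Its oracles make sure that Lemma~\ref{lem:insert} allows these insertions.

\highlight{Construction} We define an automaton $X^h_s$ for each $h\in\nat$ and each profile $s$ of $P$, by describing its language at $(b,N)$.

The automaton $X^0_s$ accepts a letter $a$ when some transition labeled $a$ has profile $s$. This does not depend on $(b,N)$, since $N\geqslant2$. It accepts $\varepsilon$ when $\varepsilon\in\up{n-1}P_s(b,N)$, which it tests with an incrementing $\varepsilon$-loop followed by a check. It accepts nothing else.

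Let $e,f$ be stable profiles and let $y$ be a profile with $eyf\neq0$. An \emph{$(e,y,f)$-site of height $h$} is a word $w_1\cdots w_\ell$ such that:
\begin{itemize}
\item every $w_i$ belongs to both $X^h_e(b,N)$ and $X^h_f(b,N)$;
\item there are $N$ disjoint nonempty intervals $[i,j]$ with $w_i\cdots w_j\in\up{n-1}P_y(b,N)$.
\end{itemize}
Sites are accepted by iterating $X^h_e\cap X^h_f$. The second condition is tested by a counter of level $n-1$ with oracle $P_y$. This counter is incremented after each $w_i$, and only the state between two iterations is marked.

A \emph{component of type $t$} is either a word of $X^h_t(b,N)$, or an $(e,y,f)$-site of height $h$ with $eyf=t$. The automaton $X^{h+1}_s$ accepts the concatenations of one or more components whose sequence of types is $b$-bounded and has product $s$. It uses fresh $B$-counters to enforce the bound. Note that $X^h_s(b,N)\subseteq X^{h+1}_s(b,N)$.

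Let $\Ss$ be the semigroup of sets of profiles, where $TT'$ is the set of nonzero products $tt'$ with $t\in T$ and $t'\in T'$. Let $\kappa=9|\Ss|$ and $H=1+|\Ss|(\kappa+2)$. We define $\Diamond_nP$ as the union of the $X^H_s$ for $s$ accepting. It suffices to prove that $X^H_s\approx\dn nP_s$ for every $s$.

\highlight{Soundness} We show $X^h_s\sqsubseteq\dn nP_s$ by induction on $h$. For $h=0$, note that $v\leqslant_{n-1,N}\varepsilon$ implies $\varepsilon\leqslant_{n,N}v$.

For the inductive step, fix $b$, and let $b_1\geqslant b$ be given by the induction hypothesis for all profiles. Fix $N$, take $N'$ large, and consider an $(e,y,f)$-site $u=w_1\cdots w_\ell$ at $(b,N')$. By induction, there are words $\alpha(w_i)\in P_e(b_1,N)$ and $\beta(w_i)\in P_f(b_1,N)$ above $w_i$ for $\leqslant_{n,N}$. Extend $\alpha$ and $\beta$ to products of consecutive $w_i$.

Cut $u$ at the beginning of each of its $N'$ intervals. Ramsey's theorem gives a factorization $u=u_0wu_1$ with $w\equiv_{n,N}ww$ and $w=xq$, where $x$ is the word of one of the intervals. Choose $v\in P_y(b,N)$ with $v\leqslant_{n-1,N}x$. By Fact~\ref{fct:pre}(a), $v\beta(q)\leqslant_{n-1,N}w$. Lemma~\ref{lem:insert} then gives
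\[ u\ \leqslant_{n,N}\ u_0w\,v\beta(q)\,wu_1\ \leqslant_{n,N}\ \alpha(u_0w)\,v\,\beta(qwu_1). \]
The last word is read along paths with profiles $e,\dots,e,y,f,\dots,f$, where $e$ and $f$ each occur at least once. This sequence is $1$-bounded because $e$ and $f$ are stable. By Lemma~\ref{lem:prof}(a), the word belongs to $P_{eyf}(b_2,N)$, where $b_2=b_1(b_1+2)$.

So every component of type $t$ belongs to $\dn nP_t(b_2,N)$. A second use of Lemma~\ref{lem:prof}(a) gives $X^{h+1}_s(b,N')\subseteq\dn nP_s(b_2(b_2+2),N)$.

\highlight{Completeness} We now show $\dn nP_s\sqsubseteq X^H_s$. Fix $b$. By Ramsey's theorem with $b+3$ blocks, there is a number $p$ with the following property.
\begin{quote}
$(*)$ Every $b$-bounded sequence of $p$ profiles with nonzero product splits into three nonempty blocks, the second of which has a stable product.
\end{quote}
Let $b'=\max(b,2p+2)$, and fix $N$. For a word $w$, define
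\[ V_k(w)=\{s\mid w\in\dn nP_s(b,k)\}\qquad\text{and}\qquad D_h(w)=\{s\mid w\in X^h_s(b',N)\}. \]
We need some $k$ such that $V_k(w)\subseteq D_H(w)$ for all $w$. For the empty word, $V_N(\varepsilon)\subseteq D_0(\varepsilon)$ by Fact~\ref{fct:pre}(a).

Fact~\ref{fct:pre}(c) and Lemma~\ref{lem:prof}(b) allow us to \emph{cut} a word at boundedly many places. Precisely, for all $k$ and $r$, the following holds when $k'$ is large enough. If $s\in V_{k'}(w_1\cdots w_r)$, there is a $b$-bounded path $\pi_1\cdots\pi_r$ such that the $\pi_i$ have profiles at $(b,k)$ with product $s$, and the label of $\pi_i$ is above $w_i$ for $\leqslant_{n,k}$.

Let $k_1=3(N+1)$. We take $k_{h+1}\geqslant k_h$ large enough for the cuts made below with $k=k_h$; their number depends only on $p$, $n$, $\eta$ and $N$. A pair $(w,T)\in A^*\times\Ss$ is \emph{$h$-good} when
\[ V_{k_h}(w)\subseteq T\subseteq D_h(w). \]
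An $h$-good pair is also $(h+1)$-good. If $(w,T)$ and $(w',T')$ are $h$-good, then $(ww',TT')$ is $(h+1)$-good, by cutting once. For a letter $a$, the pair $(a,D_1(a))$ is $1$-good. Indeed, $a\leqslant_{n,k_1}v$ implies $v=v_0av_1$ with $v_0,v_1\leqslant_{n-1,N}\varepsilon$, and Lemma~\ref{lem:prof}(b) provides three components. The next two lemmas deal with long products.

\begin{lemma}\label{lem:wide}
Let $T\in\Ss$ be idempotent and let $(w_1,T),\dots,(w_\ell,T)$ be $h$-good, with $\ell\geqslant1$. Then $V_{k_{h+1}}(w_1\cdots w_\ell)\subseteq D_{h+1}(w_1\cdots w_\ell)$.
\end{lemma}

\begin{proof}
The \emph{class} of a nonempty interval $[i,j]$ is the $\equiv_{n-1,N}$-class of $w_i\cdots w_j$. Call an interval \emph{saturated} when the class of any of its subintervals is the class of $N+2$ disjoint subintervals of it.

We claim that $[1,\ell]$ splits into singletons and saturated intervals, whose number is bounded independently of $\ell$. If an interval is not saturated, some class occurs in it, but on at most $N+1$ disjoint subintervals. Then some $N+1$ indices meet all the subintervals of this class. Taking these indices as singletons leaves at most $N+2$ intervals, in each of which fewer classes occur. The claim follows by induction on the number of classes.

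Break the saturated intervals of length at most $2p$ into singletons. In each longer one, break off the first $p$ and the last $p$ indices as singletons. Let $s\in V_{k_{h+1}}(w_1\cdots w_\ell)$, and cut at all these places. Each singleton receives a profile in $T$, so its word is a component of that type.

Consider one of the long saturated intervals. Apply $(*)$ to its first $p$ and to its last $p$ profiles. Its path then splits into five subpaths with profiles $t,e,y,f,t'$, where $e$ and $f$ are stable. Since $T$ is idempotent, $t,e,f,t'\in T$. The middle subpath has a label $v\in P_y(b,N)$, which is above the word $x$ of some subinterval for $\leqslant_{n,N}$. Hence $v\leqslant_{n-1,N}x$.

By saturation, there are $N$ disjoint subintervals with the class of $x$ that avoid both ends of the interval. Moreover, $T\subseteq D_h(w_i)$ for every $i$. So the word of the interval is a concatenation of three components: its first $w_i$, with type $t$, an $(e,y,f)$-site, and its last $w_i$, with type $t'$.

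The types of all these components are profiles of consecutive subpaths of a $b$-bounded path, and their product is $s$. Therefore $s\in D_{h+1}(w_1\cdots w_\ell)$.
\end{proof}

We write $\Js$ for Green's relation on $\Ss$. Recall that if $T$ is idempotent and $U=TUT$ is $\Js$-equivalent to $T$, then $U$ belongs to the maximal subgroup whose identity is $T$.

\begin{lemma}\label{lem:idem}
Under the hypotheses of Lemma~\ref{lem:wide}, there is $T'$ such that $(w_1\cdots w_\ell,T')$ is $(h+3)$-good, and either $T'=T$ or $T'<_{\Js}T$.
\end{lemma}

\begin{proof}
If $\ell\leqslant2p+2$, take $T'=T^\ell=T$. We may cut everywhere, and every sequence of length $\ell$ is $b'$-bounded.

Otherwise, write $w_1\cdots w_\ell=u_1u_2u_3$, where $u_1$ and $u_3$ each consist of $p$ of the $w_i$. Let $E$ be the set of stable elements of $T$, and let $U=TET$. Then $U\subseteq T$ and $U=TUT$. Also $U$ is idempotent, since $tet'=(tee)(eet')$. By $(*)$, the pairs $(u_1,U)$ and $(u_3,U)$ are $(h+1)$-good. By Lemma~\ref{lem:wide}, so is $(u_2,Z)$, where $Z=D_{h+1}(u_2)$. We take $T'=UZU$.

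We have $T'\leqslant_{\Js}U\leqslant_{\Js}T$. Assume that these three elements are $\Js$-equivalent. Then they lie in the group of $T$, and $U=T$ since $U$ is idempotent. So each element of $T$ is the product of a sequence $t,e,\dots,e,t'$ over $T$ with $e$ stable, and of any chosen length at least $3$. Such a sequence is $2$-bounded. Hence $T\subseteq Z$, and therefore $T\subseteq T'$. Multiplying by powers of $T'$ gives $T'\subseteq T'^2\subseteq T'^3\subseteq\cdots$. Some power of $T'$ equals $T$, so $T'=T$.
\end{proof}

It remains to bound the height. Recall the factorization forest theorem~\cite{Sim,Kuf}: the product of any nonempty sequence over $\Ss$ can be evaluated along a tree of height at most $3|\Ss|$, in which each inner node has either two children, or children that all carry the same idempotent.

\begin{lemma}\label{lem:forest}
Let $I$ be an ideal of $\Ss$, and let $(w_1,T_1),\dots,(w_\ell,T_\ell)$ be $h$-good, with $\ell\geqslant1$ and all $T_i\in I$. Then $(w_1\cdots w_\ell,T)$ is $(h+|I|(\kappa+2))$-good for some $T$.
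\end{lemma}

\begin{proof}
We use induction on $|I|$. Removing a maximal $\Js$-class from $I$ leaves an ideal $I'$, possibly empty. Call an interval of indices \emph{low} when its word forms an $(h+\kappa)$-good pair with an element of $I'$.

Suppose that an interval has no low subinterval. Then its word forms an $(h+\kappa)$-good pair with the product of its $T_i$. To see this, go up a factorization forest, spending at most $3$ per layer. At an idempotent node, Lemma~\ref{lem:idem} must return $T'=T$, because otherwise $T'\in I'$ and the node would be low.

Now take the shortest prefix of $[1,\ell]$ that ends with a low interval. What precedes that interval has no low subinterval. So the word of the prefix forms an $(h+\kappa+1)$-good pair with an element of $I'$. Remove this prefix and repeat, until the remainder has no low subinterval. Apply the induction hypothesis to the sequence of removed prefixes, if there are any, and multiply by the remainder, if it is nonempty.
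\end{proof}

Applied to the letters of a nonempty word $w$ with $I=\Ss$, Lemma~\ref{lem:forest} gives $V_{k_H}(w)\subseteq D_H(w)$. This completes the proof of Proposition~\ref{prop:down}.\qed

\subsection{From Level $m$ to Level $m-1$}\label{sec:lower}

We prove Proposition~\ref{prop:lower}. Instead of counting valid pieces of $c$, the automaton $P'$ counts places where a valid piece could be inserted. By Lemma~\ref{lem:insert}, this is a condition of level $m-1$.

\highlight{Construction} Let $R$ be obtained from $P$ by deleting the transitions that reset or check $c$, and then forgetting $c$. In this section, profiles are those of $R$. Let $R^c_s$ be the automaton $R_s$ restricted to the paths that are pieces of $c$; the finite control can test this. For each stable profile $e$, set
\[ Q_e=\bigcup_{ss'=e}\bigl(Q\cap\Diamond_mR^c_s\bigr)\cdot R_{s'}. \]
By Proposition~\ref{prop:down}, its counters are as required in (ii).

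Since $e$ is idempotent, each of its tags $\lab{d,x}$ satisfies $d\leqslant x$. Let $\bar e$ be obtained from $e$ by replacing each $\lab x$ with $\lab0$ and each $\lab{d,x}$ with $\lab{d,d}$. Then $\bar e$ is stable, and a path with profile $e$ also has profile $\bar e$. We call a path with profile $\bar e$ a \emph{loop}.

The automaton $P'$ simulates $P$ without the counter $c$. In each zone of $c$ that is followed by a check, it selects a stable profile $e$ and a sequence of consecutive subpaths, and performs two tests.

First, it verifies that each of these subpaths is a loop. The finite control handles the endpoints and which actions occur. No new counter is needed for the rest:
\begin{itemize}
\item A counter with tag $\lab{0,0}$ is reset at the beginning of each subpath.
\item A counter with tag $\lab{1,1}$ is checked at the end of each subpath. Its current zone in the simulated run is then known to be large, so the reset or check that closes this zone is executed as a reset.
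\end{itemize}
With these actions, the checks on $C$ succeed exactly when they succeed in the simulated run and the selected subpaths are loops.

Second, it uses a new counter $c_e$ of level $m-1$ with oracle $Q_e$. This counter is incremented after each loop and checked at the end of the sequence. Its marked states are the boundaries of the loops, so its pieces are the products of consecutive loops.

\highlight{Proof that $P\sqsubseteq P'$} Fix $b$. By Proposition~\ref{prop:down}, there is $b'\geqslant b$ such that for each $N$, some $N_1\geqslant N$ satisfies $\dn mR^c_s(b,N_1)\subseteq\Diamond_mR^c_s(b',N)$ for all $s$. Let $\ell$ be the length given by Ramsey's theorem for $\max(N,b+1)$ blocks, and let $N'=2\ell(N_1+1)$.

Consider a $(b,N')$-run of $P$ and a zone of $c$ followed by a check. This zone contains a subpath $z_1z'_1\cdots z_\ell z'_\ell$ in which the $z_i$ are valid pieces. As a path of $R$, it has a profile at $(b,N')$, with tags $\lab0$ and $\lab{1,0}$ for the $S$-counters. By Lemma~\ref{lem:prof}(b), its $2\ell$ parts have profiles at $(b,N_1)$ with nonzero product. Ramsey's theorem, applied to the paths $z_iz'_i$, gives $\max(N,b+1)$ consecutive blocks with the same idempotent profile $e$. This profile is stable. We let $P'$ select $e$ and these blocks.

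Each block is a valid piece of $c$, with some profile $s$ and label $x$, followed by a path with some profile $s'$ and label $x'$, where $ss'=e$. Choose $v\in Q(b,N_1)$ with $v\leqslant_{m,N_1}x$. Then $v\in\dn mR^c_s(b,N_1)$, and so $vx'\in Q_e(b',N)$. Since $vx'\leqslant_{m-1,N}xx'$, the block is a valid piece of $c_e$. Doing this in every checked zone yields a $(b',N)$-run of $P'$ on the same word.

\highlight{Proof that $P'\sqsubseteq\dn mP$} Below, paths are compared through their labels. Fix $b$, and let $b_1\geqslant b$ be given by $\Diamond_mR^c_s\sqsubseteq\dn mR^c_s$ for all $s$. Let $b_2=b_1(b_1+2)$ and $b'=b_2(b_2+2)$. Fix $N$, take $N'$ large, and consider a $(b,N')$-run of $P'$. Let $\rho$ be the path of $P$ that it simulates. We enlarge $\rho$ so as to satisfy the checks on $c$.

Consider one of the selected sequences of loops. It contains $N'$ valid pieces of $c_e$. Cutting at their beginnings and using Ramsey's theorem, we find a product of consecutive loops $w=xq$ such that $w\equiv_{m,N}ww$ and $x$ is a valid piece of $c_e$. By definition of $Q_e$, there are a word $v\in Q(b,N)$ and paths $z,z'$ such that:
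\begin{itemize}
\item $z$ is a piece of $c$ and $v\leqslant_{m,N}z$, so this piece is valid at $(b,N)$;
\item $z$ and $z'$ have profiles at $(b_1,N)$ with product $e$, so $zz'$ is a loop at $(b_2,N)$;
\item $vz'\leqslant_{m-1,N}x$, so $zz'\leqslant_{m-1,N}x$ by Fact~\ref{fct:pre}(a).
\end{itemize}
Let $y=(zz'q)^N$. Then $y\leqslant_{m-1,N}w^N\equiv_{m,N}w$, and Lemma~\ref{lem:insert} gives
\begin{equation}\label{eq:grow}
w\leqslant_{m,N}wyw.
\end{equation}
The path $wyw$ is a product of loops, so it has profile $\bar e$ at $(b',N)$. Replace $w$ by $wyw$, simultaneously in all the selected sequences, and call the resulting path $\rho'$. By~\eqref{eq:grow}, $\rho\leqslant_{m,N}\rho'$. It remains to verify that $\rho'$ is a $(b',N)$-run.

Every checked zone of $c$ now contains $N$ copies of a valid piece $z$, so it is large.

Consider a $B$-counter. Since $\bar e$ is stable, its tag is $0$ or $\rs$. In the first case, the replacement adds no increment. In the second case, it changes the path only between the first and the last reset in $wyw$, and $wyw$ is $b'$-bounded. Hence $\rho'$ is $b'$-bounded.

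Finally, consider a counter of $C$ and one of its zones in $\rho'$ that is followed by a check. If this zone lies between two resets or checks of the same path $wyw$, it is large because $wyw$ has a profile. Otherwise, it is obtained from a large zone of $\rho$ by enlarging the subpaths $w$ that this zone contains entirely. Fix $N$ non-overlapping valid pieces in the original zone, and consider one such $w$.
\begin{itemize}
\item Suppose that one of the pieces contains $w$. As $w$ does not reset or check the counter, neither does $y$. So the enlarged subpath is still a piece. It is still valid by~\eqref{eq:grow}, since the level of the counter is at most $m$.
\item Otherwise, we can write $w=w'w''$ so that no piece straddles the cut. Since $wyw=w'(w''yw')w''$, the replacement is an insertion at this cut, and it leaves all the pieces intact.
\end{itemize}
So the zone is large in $\rho'$. This completes the proof of Proposition~\ref{prop:lower}.\qed

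\section{Conclusion}

Membership and separation for regular cost functions are decidable at all levels $\Sigma_n$ and $\Pi_n$, over any finite basis. The proof gives more: by Proposition~\ref{prop:down} and Corollary~\ref{cor:sat}, satisfiability is decidable for every family built from $B$-automata and $S$-automata using union, intersection, concatenation and the operators $\dn n$, in any order.

We have not settled the levels $\mathcal B\Sigma_n$ of Boolean combinations. They call for alternating chains of unbounded length, whereas an oracle automaton describes a chain of one fixed length. Two further questions remain. One is whether the sentences defining the sublevel sets of a separator can be taken as instances of a single formula with a bound parameter. The other is the complexity of the problems, for which our construction gives no elementary bound.

\end{document}
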